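\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cO}{\mathcal{O}}

\title{\small\bf AN OPTIMALLY COMPETITIVE NONCLAIRVOYANT POLICY\\
FOR TOTAL FLOW TIME ON PARALLEL SERVERS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider $m$ identical servers that process $n$ jobs released over time,
with preemption and migration, when the size of a job is unknown until it
finishes. We give a randomized policy whose expected total flow time is
$O(\log(2+n/m))$ times the offline optimum. This matches the known lower
bounds for every $m$, and removes a logarithmic factor from the
$O(\log n\,\log(n/m))$ bound of Becchetti and Leonardi. In particular, on two
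or more servers, the optimal competitive ratio has the same order in $n/m$
whether or not job sizes are known.
\end{abstract}

\section{Introduction}
\label{intro}

On a single server, the Shortest Remaining Processing Time (SRPT) policy
minimizes total flow time, the sum over all jobs of the time from release to
completion \cite{Schrage}. On $m\ge2$ identical servers no online policy is
optimal, but the order of the loss is known. Leonardi and Raz \cite{LR} showed
that on $n$ jobs SRPT is within a factor $O(\log(n/m))$ of the offline
optimum, and that no randomized online policy achieves a smaller order.

SRPT must know the job sizes. A policy is {\em nonclairvoyant} if it learns
the size of a job only by completing it. Such a policy is {\em
$c$-competitive} if its expected total flow time is at most $c$ times the
offline optimum on every instance. Throughout, the instance is fixed before
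the policy makes its random choices; that is, the adversary is oblivious.

Motwani, Phillips, and Torng \cite{MPT} introduced this model. For one server,
they proved lower bounds of $\Omega(n^{1/3})$ for deterministic policies and
$\Omega(\log n)$ for randomized ones. Kalyanasundaram and Pruhs \cite{KP}
proposed the Randomized Multilevel Feedback (RMLF) policy, which lowers the
priority of a job each time its attained service crosses a random threshold,
and showed that it is $O(\log n\log\log n)$-competitive. Becchetti and
Leonardi \cite{BL} obtained the optimal $O(\log n)$ bound for a version of
RMLF on one server.

For parallel servers, the bound in \cite{BL} is
\[
 O\bigl(\log n\cdot\min\{\log(n/m),\log P\}\bigr),
\]
where $P$ is the ratio of the largest size to the smallest. To our knowledge
it has not been improved. It is the product of the price of not knowing sizes
and the price of having several servers, while the known lower bounds account
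for only one of the two. Even for $m=2$, the optimal ratio has been known only
to lie between $\log n$ and $\log^2n$. Better ratios are possible if the
policy is given faster servers than the optimum \cite{KPspeed,CGKK}; see
\cite{PST} for a survey.

In this paper, we close the gap, without extra speed or extra servers, by
showing that the two prices need not multiply.

\subsection{Main result}

Our policy, {\em Deferred Multilevel Feedback} (DMLF), is defined in Section
\ref{sec:model}. It needs to know neither $n$ nor an upper bound on the sizes.
As is customary for multilevel feedback policies, we assume that some positive
lower bound on the sizes is known, and we take it as the unit of time. Let $F$
be the total flow time under DMLF, and let $F^{\rm opt}$ be the offline
optimum.

\begin{theorem}\label{upshot}
DMLF is nonclairvoyant, and there is an absolute constant $C$ such that, for
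every $m\ge1$ and every instance with $n$ jobs,
\[
 \E[F]\le C\log\Bigl(2+\frac nm\Bigr)F^{\rm opt}.
\]
\end{theorem}

The following informal picture explains the design. A job that RMLF stops at a
threshold near $x$ may have only about $x/\log n$ work left. With several
servers, a policy can also fall behind by about $mx$ work, because a few long
jobs run while other servers are idle. If those long jobs are later completed
ahead of newer ones, the backlog passes to about $m\log n$ nearly finished
jobs. This can happen at logarithmically many scales $x$.

DMLF adds two rules. The first keeps the backlog in the jobs that caused it:
whenever the high priority jobs have left a certain amount of capacity unused,
the oldest of them are {\em deferred} to a lower priority. A deferred job may
itself be almost finished, and such jobs must not accumulate. So the second
rule serves deferred jobs last in first out, after random pauses.

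The analysis resembles the pathwise method that Gromoll and Keutel \cite{GK} used
to compare SRPT with Shortest Job First; see also \cite{DGP}. They cut the
state at a {\em frontier}. Beyond the frontier, the state is determined by the
primitives, and the rest is controlled through the workload. Here each
priority level has a frontier in the order of release. At most $m$ jobs of the
level lie behind it. Beyond it, we have explicit expressions for the residual
sizes, and a workload comparison limits how many of them can be large. The
position of the frontier depends on the whole history, but it only selects a
final segment of a sequence, so a maximal inequality suffices to handle it.

The levels and their random thresholds are those of \cite{KP,BL}, in a
discrete form. Comparing workloads from a time at which servers were
available, and reducing the number of relevant scales to $\log(n/m)$, are
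ideas from \cite{LR,BL}. The deferral rule, the randomized stacks, and their
analysis are the new ingredients.

\subsection{Implications for comparing performance}

For $m\ge2$, every randomized online policy has competitive ratio
$\Omega(\log(n/m))$, even if sizes are revealed on release \cite{LR}. For
$m=1$, every randomized nonclairvoyant policy has competitive ratio
$\Omega(\log n)$ \cite{MPT}. Neither bound depends on the unit of time.
Together with Theorem \ref{upshot}, they give the following.

\begin{corollary}
For every $m\ge1$, the optimal competitive ratio of randomized nonclairvoyant
policies for total flow time is $\Theta(\log(2+n/m))$.
\end{corollary}

Thus on two or more servers, DMLF has the same worst-case order in $n/m$ as
SRPT. This does not say that the two policies perform alike on each instance.

A related phenomenon is known in steady state. In the M/G/$m$ queue, the cost
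of dividing one fast server into $m$ slow ones is bounded by an additive term,
both for SRPT \cite{GSH} and for the Gittins policy \cite{SGH,HS}. The Gittins
policy handles unknown sizes by using their distribution. DMLF uses no
distributional information, and its guarantee holds for arbitrary release
times and sizes. Our proof does use both migration and the obliviousness of
the adversary, and we make no attempt to optimize constants.

\subsection{Notation}

Write $a\wedge b=\min\{a,b\}$ and $a^+=\max\{a,0\}$, and let $1\{\cdot\}$
denote an indicator. For a set of times, $|\cdot|$ is Lebesgue measure; for a
finite set it is cardinality. Empty sums are zero, and all processes are right
continuous. For a finite sequence $w=(w_1,\dots,w_A)$ of nonnegative numbers,
define its {\em excess} by
\begin{equation}\label{excess}
 \Delta(w)=\max_{0\le h\le A}\sum_{i=h+1}^{A}
 \bigl(1\{w_i>0\}-40\cdot1\{w_i\ge1\}\bigr).
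\end{equation}
Then $\Delta(w)\ge0$. In any final segment of $w$, the number of positive
terms is at most $\Delta(w)$ plus $40$ times the number of terms that are at
least one.

\section{The model: DMLF and a reference schedule}
\label{sec:model}

This section defines the two schedules that we compare. Both are driven by the
same instance.

{\bf Primitives.} Jobs $j=1,\dots,n$ have release times $0\le
r_1\le\dots\le r_n$ and sizes $p_j\ge1$. Let $W=\sum_jp_j$. A job is {\em
present} from its release until its completion. Each of the $m$ servers works
at unit rate, and a job runs on at most one server at a time. Under DMLF, let
$a_j(t)$ be the service attained by job $j$ by time $t$, and let
$v_j(t)=p_j-a_j(t)$ be its residual size.

{\bf Reference schedule.} Fix any deterministic schedule that serves released
jobs at total rate at most $m$. Let $\cO(t)$ be the set of jobs present in it
at time $t$, so that its total flow time is $F^*=\int_0^\infty|\cO(t)|\,dt$.
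The only property that we use is
\begin{equation}\label{reference}
 \sum_{j\notin\cO(t):\ s\le r_j\le t}p_j\le m(t-s),\qquad 0\le s\le t.
\end{equation}

{\bf Thresholds.} Let
\[
 \ell_j=1+\bigl\lceil2\log_2(1+j/m)\bigr\rceil,\qquad \ell=\ell_n.
\]
For each job $j$ and each $k\ge1$, draw an independent variable
$\xi_{j,k}\in\{0,\dots,\ell_j-1\}$ with $\Prob(\xi_{j,k}\ge d)=2^{-d}$ for
$d=0,\dots,\ell_j-1$. Define
\[
 b_{j,0}=0,\qquad b_{j,k}=2^k(2\ell_j-\xi_{j,k}),\quad k\ge1.
\]
Put $B_k=\ell\,2^{k+2}$. The quantities $\ell$ and $B_k$ appear only in the
analysis. Note that $\ell\ge2$, that $b_{j,k}\ge2^k$ for $k\ge1$, and that
\begin{equation}\label{thresholds}
 b_{j,k}<b_{j,k+1}\le B_k,\qquad k\ge0.
\end{equation}

{\bf Levels.} The policy maintains times
$t=\theta_0(t)\ge\theta_1(t)\ge\theta_2(t)\ge\cdots$, all initially zero and
nondecreasing in $t$. The {\em level} of a present job $j$ at time $t$ is the
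largest $k\ge0$ such that
\[
 a_j(t)\ge b_{j,k}\quad\text{or}\quad r_j<\theta_k(t).
\]
Levels never decrease. A job at level $k$ is {\em deferred} if
$a_j(t)<b_{j,k}$. Let $N_k(t)$ be the number of jobs at level $k$. Lower
levels have priority, so the number of servers {\em offered} to level $k$ is
\[
 c_k(t)=\Bigl(m-\sum_{l<k}N_l(t)\Bigr)^+.
\]
For $k\ge1$ and $i=1,\dots,m$, define the clocks
\[
 H_{k,i}(t)=\int_0^t1\{c_k(s)\ge i\}\,ds,\qquad
 H_k(t)=\sum_{i=1}^mH_{k,i}(t)=\int_0^tc_k(s)\,ds.
\]

{\bf Cuts.} Let $k\ge1$. Each time $H_k$ first reaches a positive multiple of
$16m2^k$, a {\em $k$-cut} occurs: $\theta_k$ is set equal to the current value
of $\theta_{k-1}$. It is constant between $k$-cuts. At a $k$-cut, consider the
present jobs $j$ with $a_j<b_{j,k}$ and
\[
 \theta_k^{\rm old}\le r_j<\theta_k^{\rm new}.
\]
Their names are appended, in increasing order, to a list $\mathcal L_k$, which
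is initially empty.

{\bf Stacks.} Each level $k\ge1$ has $m$ stacks, initially empty. Each time
$H_{k,i}$ first reaches a positive multiple of $8\cdot2^k$, a new {\em item}
is pushed on stack $(k,i)$. If $\mathcal L_k$ is nonempty, the item removes
the first name from the list and {\em carries} that job, whatever the job's
current status. Otherwise it carries no job. Every item begins with a {\em
pause} of length $2^kD$, where $D$ is drawn independently with
$\Prob(D\ge x)=\varphi(x)$, and
\[
 \varphi(x)=\begin{cases}e^{-x}(1+x)^{-2},&x\ge0,\\1,&x<0.\end{cases}
\]
The top item of stack $(k,i)$ is {\em active} whenever $c_k(t)\ge i$. Its
pause elapses at unit rate while it is active. An item is discarded once its
pause is over and it does not carry a job that is deferred at level $k$.

{\bf Service.} The $c_k(t)$ servers offered to level $k$ are used as follows.
\begin{enumerate}
\item[(S1)] Each active item of level $k$ whose pause is over runs the job
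that it carries.
\item[(S2)] The remaining offered servers run the other jobs of level $k$, in
increasing order of index.
\end{enumerate}
Level $0$ uses only (S2). A pause does not occupy a server, so exactly
$c_k(t)\wedge N_k(t)$ jobs of level $k$ are running.

If several updates fall at one instant, levels are treated in increasing
order. Within a level, pushes come first, in increasing order of $i$, and the
cut comes last. Since $H_{k,i}(t)\le t$, a bounded interval contains only
finitely many cuts and pushes. Hence it contains finitely many events of any
kind, and the schedule is well defined and piecewise constant. No server idles
while a job waits. The rules use only releases, attained service, completions,
and the random draws, so the policy is nonclairvoyant.

\section{Pathwise comparison}
\label{sec:path}

The results of this section hold for every outcome of the random draws. Our
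aim is Corollary \ref{pathbound}, which bounds $N_k(t)$ in terms of the
reference schedule and the excesses of $m+1$ explicit sequences.

We begin with the bookkeeping of deferred jobs.

\begin{lemma}\label{lists}
Let $k\ge1$.
(i) Each $k$-cut appends fewer than $m$ names to $\mathcal L_k$, and the list
always holds fewer than $m$ names.
(ii) Names are appended in increasing order over time, and every job deferred
at level $k$ has had its name appended.
\end{lemma}

\begin{proof}
A job listed at a $k$-cut at time $s$ was released before $s$, and was present
below level $k$ just before $s$. Since $H_k$ first reaches a new value at $s$,
we have $c_k>0$ just before $s$. So fewer than $m$ jobs were then below level
$k$.

If $s<s'$ are consecutive $k$-cuts, the number of pushes at level $k$ during
$(s,s']$ is at least
\[
 \sum_{i=1}^m\Bigl(\frac{H_{k,i}(s')-H_{k,i}(s)}{8\cdot2^k}-1\Bigr)=2m-m=m.
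\]
Thus the list is emptied before the next names are appended, which proves (i).

Successive $k$-cuts list jobs from successive disjoint intervals of release
times. A job deferred at level $k$ has $a_j<b_{j,k}$ and hence $r_j<\theta_k$.
It was therefore listed at the cut that moved $\theta_k$ past $r_j$. This
proves (ii).
\end{proof}

Next we show that little capacity has been lost since $\theta_k(t)$. Let
$a_j^k(t)$ be the service that job $j$ has received by time $t$ while at
levels below $k$. By \eqref{thresholds},
\begin{equation}\label{cap}
 a_j^{k+1}(t)\le p_j\wedge B_k.
\end{equation}
Define
\[
 J_k(t)=\{j:\theta_k(t)\le r_j\le t\},\qquad
 \Lambda_k(t)=m(t-\theta_k(t))-\sum_{j\in J_k(t)}a_j^k(t).
\]

\begin{lemma}\label{lost}
For all $k\ge0$ and $t\ge0$, $\Lambda_k(t)\le32m2^k$.
\end{lemma}

\begin{proof}
We have $\Lambda_0\equiv0$. Let $k\ge1$, and assume the bound for $k-1$. At
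time zero, $\Lambda_k=0$. At a $k$-cut at time $s$, we have
$\theta_k(s)=\theta_{k-1}(s)$. Since $a_j^k\ge a_j^{k-1}$,
\[
 \Lambda_k(s)\le\Lambda_{k-1}(s)\le16m2^k.
\]
Between $k$-cuts, $\theta_k$ is constant. Every job below level $k$ belongs to
$J_k$, and these jobs occupy $m-c_k$ servers. So $\Lambda_k$ grows at rate
$c_k$, and gains at most $16m2^k$ before the next $k$-cut.
\end{proof}

This yields the workload comparison. Define
\[
 R_k(t)=2^{-k}\sum_{j\in\cO(t)}a_j(t)\,1\{a_j(t)\le2B_k\}.
\]

\begin{lemma}\label{workload}
For all $k\ge0$ and $t\ge0$,
\begin{equation}\label{workbound}
 2^{-k}\sum_{j\in J_{k+1}(t)\setminus\cO(t)}v_j(t)\le128m+R_k(t).
\end{equation}
Moreover,
\begin{equation}\label{sumR}
 \sum_{k\ge0}R_k(t)\le16\,\ell\,|\cO(t)|.
\end{equation}
\end{lemma}

\begin{proof}
Suppress $t$, and write $J=J_{k+1}$, $\Lambda=\Lambda_{k+1}$, and
$a_j'=a_j^{k+1}$. By \eqref{reference},
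\[
 \sum_{j\in J\setminus\cO}p_j\le m(t-\theta_{k+1})=\Lambda+\sum_{j\in J}a_j'.
\]
Since $v_j\le p_j-a_j'$, it follows that
\begin{equation}\label{work1}
 \sum_{j\in J\setminus\cO}v_j\le\Lambda+\sum_{j\in J\cap\cO}a_j'.
\end{equation}
All service given to $J$ by DMLF took place in $[\theta_{k+1},t]$, so
$\sum_{j\in J}(a_j-a_j')\le\Lambda$. If $a_j>2B_k$, then \eqref{cap} gives
$a_j'\le a_j-a_j'$. Such jobs therefore contribute at most $\Lambda$ to the
last sum in \eqref{work1}, and the others contribute at most $2^kR_k$. By
Lemma \ref{lost}, $2\Lambda\le128m2^k$, which proves \eqref{workbound}.

A job $j\in\cO$ contributes to $R_k$ only if $a_j2^{-k}\le8\ell$. Its
contributions form a geometric series with ratio $1/2$, whose sum is at most
$16\ell$. This proves \eqref{sumR}.
\end{proof}

We now introduce the {\em frontier} of level $k$. Let $f_k(t)$ be the largest
index of a job that has been run at level $k$ under rule (S2) during $[0,t]$,
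with $f_k(t)=0$ if there is none. Define
\[
 U_k(t)=\{j\in J_{k+1}(t):j>f_k(t)\}.
\]
This is a final segment of the jobs released by time $t$. It may include
completed jobs and jobs at levels below $k$.

\begin{lemma}\label{frontier}
Let $k\ge0$ and $t\ge0$.
(i) At most $m$ of the jobs at level $k$ at time $t$ lie outside $U_k(t)$.
(ii) If $j\in U_k(t)$, then $a_j(t)\le b_{j,k}$, and $j$ has not been above
level $k$ during $[0,t]$.
\end{lemma}

\begin{proof}
Every job at level $k$ belongs to $J_{k+1}(t)$. So for (i), it suffices to
count those of index at most $f=f_k(t)$, and we may assume $f\ge1$. Take a
time $s\le t$ at which $f$ runs at level $k$ under (S2). At that time, every
job of smaller index that is present at a level at most $k$ is also running.
There are thus at most $m$ such jobs, counting $f$. All jobs of smaller index
were released by $s$, and levels never decrease, so the bound persists at time
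$t$.

For (ii), $r_j\ge\theta_{k+1}(s)$ for all $s\le t$, so no cut has moved $j$
above level $k$. If $a_j$ reaches $b_{j,k}$ and $j$ is still present, then by
\eqref{thresholds} it is at level $k$ and is not deferred. It can then be run
only under (S2), which does not happen by time $t$ because $j>f_k(t)$.
\end{proof}

Part (ii) bounds residual sizes beyond the frontier from below, in terms of
the thresholds alone. For $k\ge1$, define the {\em overshoots}
\[
 o_{j,k}=2^{-k}(p_j-b_{j,k})^+.
\]
Then
\begin{equation}\label{overshoot}
 v_j(t)\ge2^ko_{j,k},\qquad j\in U_k(t).
\end{equation}
Let $o^k(t)$ be the sequence of the $o_{j,k}$, in increasing order of $j$,
over all $j\notin\cO(t)$ with $r_j\le t$.

We need a corresponding description for deferred jobs. Fix $k\ge1$, a stack
$(k,i)$, and a time $t$. Number the items pushed on this stack by time $t$ as
$1,\dots,A$, in order of their pushes, and let $2^kD_h$ be the pause of item
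$h$. If item $h$ carries a job $j$ whose name was listed at time $s$, put
\[
 q_h=2^{-k}\bigl(p_j\wedge b_{j,k}-a_j(s)\bigr).
\]
Put $q_h=0$ if it carries no job. Working backward from $h=A$, define
\begin{equation}\label{recursion}
\begin{aligned}
 g_A&=2^{-k}H_{k,i}(t)-8A,\\
 g_{h-1}&=8+(g_h-D_h-q_h)^+,\\
 w_h&=q_h\wedge(D_h+q_h-g_h)^+,
\end{aligned}
\end{equation}
and write $w^{k,i}(t)=(w_1,\dots,w_A)$.

\begin{lemma}\label{stack}
If item $h$ carries a job $j\in U_k(t)$, then every later item of the stack
carries either no job or a job in $U_k(t)$, and
\[
 p_j\wedge b_{j,k}-a_j(t)=2^kw_h.
\]
In particular, $v_j(t)\ge2^kw_h$, and $j$ is deferred at level $k$ at time $t$
if and only if $w_h>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lists}(ii), later items carry jobs of larger index, which gives
the first claim. By Lemma \ref{frontier}(ii), each of these jobs, and $j$
itself, stays at level $k$ from the time it is listed until it completes or
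time $t$ is reached. It is not run under (S2), so it is served only through
its item.

Measure time by the clock $2^{-k}H_{k,i}$. Each item $h'\ge h$ is pushed at
clock time $8h'$, and needs exactly $D_{h'}+q_{h'}$ units of active time.
These items are served in preemptive last in first out order.

We claim that $g_{h'}$ is the amount of clock time, between the push of $h'$
and time $t$, during which no later item is on the stack. This is clear for
$h'=A$. If it holds for some $h'>h$, then item $h'$ uses
$g_{h'}\wedge(D_{h'}+q_{h'})$ of that time. What remains, together with the
$8$ units before its push, equals $g_{h'-1}$. The claim follows by induction.

Item $h$ has thus been active for $g_h\wedge(D_h+q_h)$ units. Its pause comes
first, so the unserved part of $q_h$ is $w_h$.
\end{proof}

Let $N_k^*(t)$ be the number of jobs in $\cO(t)$ that are present at level $k$
under DMLF, so that
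\begin{equation}\label{sumN}
 \sum_{k\ge0}N_k^*(t)\le|\cO(t)|.
\end{equation}
Define $Z_0(t)=0$ and
\[
 Z_k(t)=\Delta(o^k(t))+\sum_{i=1}^m\Delta(w^{k,i}(t)),\qquad k\ge1.
\]

\begin{corollary}\label{pathbound}
For all $k\ge0$ and $t\ge0$,
\[
 N_k(t)\le10242\,m+41N_k^*(t)+80R_k(t)+Z_k(t).
\]
\end{corollary}

\begin{proof}
Suppress $t$. Let $G$ be the number of $j\in U_k\setminus\cO$ with
$v_j\ge2^k$. By \eqref{workbound},
\begin{equation}\label{G}
 G\le128m+R_k.
\end{equation}
If $k=0$, every job in $U_0$ has $v_j=p_j\ge1$ by Lemma \ref{frontier}(ii). So
$N_0\le m+N_0^*+G$, and the claim follows.

Let $k\ge1$. By Lemmas \ref{lists} and \ref{frontier}, at most $2m$ jobs of
level $k$ are outside $U_k$ or named in $\mathcal L_k$. Every other job of
level $k$ lies in $U_k$ and falls under one of two cases.

Case one: $a_j=b_{j,k}$. Then $o_{j,k}>0$. At most $N_k^*$ of these jobs
belong to $\cO$. The set $U_k\setminus\cO$ indexes a final segment of $o^k$,
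and by \eqref{overshoot} at most $G$ terms of this segment are at least one.
By \eqref{excess}, this case covers at most $N_k^*+40G+\Delta(o^k)$ jobs.

Case two: $j$ is deferred and is carried by an item. In each stack, consider
the final segment that begins with the first item carrying a job of $U_k$. By
Lemma \ref{stack}, the positive terms $w_h$ in these segments correspond
exactly to the jobs of this case. A term $w_h\ge1$ corresponds to a job of
$U_k$ at level $k$ with $v_j\ge2^k$, and there are at most $N_k^*+G$ such jobs
in all. By \eqref{excess}, this case covers at most
$40(N_k^*+G)+\sum_i\Delta(w^{k,i})$ jobs.

Adding the bounds gives $N_k\le2m+41N_k^*+80G+Z_k$. Now apply \eqref{G}.
\end{proof}

Finally, the very high levels can be treated all at once. Let $\kappa$ be the
least $k\ge1$ with $m2^k>W$.

\begin{lemma}\label{top}
At any time, at most $3m$ jobs are at levels $\kappa$ or above.
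\end{lemma}

\begin{proof}
A job enters these levels in one of two ways. It may attain service
$b_{j,\kappa}>W/m$, which fewer than $m$ jobs ever do. Otherwise it is listed
at a $\kappa$-cut, which happens to fewer than $m$ jobs per cut. This proves
the claim before the first $\kappa$-cut.

The $\kappa$-cuts divide time into periods. In each complete period, the
capacity offered to these levels is $16m2^\kappa>W$. So at some moment of the
period an offered server is unused, and fewer than $m$ jobs are then at levels
$\kappa$ or above. Given $t$, take such a moment in the last period completed
by time $t$. Exactly one $\kappa$-cut has occurred since then, and the claim
follows.
\end{proof}

\section{Optimality of the competitive ratio}
\label{sec:ratio}

We now take expectations. We first show that $Z_k(t)$ is of order $m$ with an
exponential tail, and then integrate Corollary \ref{pathbound} over time.

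Two elementary facts are used for both kinds of excess. For $w\ge0$, put
$X(w)=1\{w>0\}-40\cdot1\{w\ge1\}$. Since $e^{1/50}\le1+1/40$ and
$e^{-39/50}\le1/2$,
\begin{equation}\label{onestep}
 e^{X(w)/50}\le1+\tfrac1{40}1\{w>0\}-\tfrac121\{w\ge1\}.
\end{equation}
Also, if $Y\ge0$ and $\Prob(Y\ge x)\le Ke^{-x/50}$ for all $x\ge0$, then
integrating the tail gives
\begin{equation}\label{tail}
 \E[e^{Y/100}]\le1+K.
\end{equation}

\begin{lemma}\label{thresholdExcess}
For all $k\ge1$ and $t\ge0$, $\E[\exp(\Delta(o^k(t))/100)]\le e^{2m}$.
\end{lemma}

\begin{proof}
The sequence $o^k(t)$ has a deterministic index set and independent terms. Fix
$j$. There is an integer $d\ge0$ such that
$\{o_{j,k}>0\}=\{\xi_{j,k}\ge d\}$, and then
$\{\xi_{j,k}\ge d+1\}\subset\{o_{j,k}\ge1\}$.

If $d\ne\ell_j-1$, then $\Prob(o_{j,k}\ge1)\ge\frac12\Prob(o_{j,k}>0)$, so
$\E[e^{X(o_{j,k})/50}]\le1$ by \eqref{onestep}. If $d=\ell_j-1$, then
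$\Prob(o_{j,k}>0)=2^{1-\ell_j}\le\epsilon_j$, where
$\epsilon_j=(1+j/m)^{-2}$. In either case,
\[
 \E\bigl[e^{X(o_{j,k})/50}\bigr]\le e^{\epsilon_j}.
\]
So the partial products of $e^{X(o_{j,k})/50-\epsilon_j}$, taken in decreasing
order of $j$, form a nonnegative supermartingale starting from one. Since
$\sum_{j\ge1}\epsilon_j\le m$, the maximal inequality gives
\[
 \Prob\bigl(\Delta(o^k(t))\ge x\bigr)\le e^{m-x/50}.
\]
The claim follows from \eqref{tail}, because $1+e^m\le e^{2m}$.
\end{proof}

The next lemma is the reason for the pauses. It holds for arbitrary job sizes,
including very small ones.

\begin{lemma}\label{stackExcess}
Let $g_A\ge0$ and $q_1,\dots,q_A\ge0$ be deterministic, and let
$D_1,\dots,D_A$ be independent with tail $\varphi$. Define $g_h$ for $h<A$,
and $w=(w_1,\dots,w_A)$, by the last two lines of \eqref{recursion}. Then
$\E[\exp(\Delta(w)/100)]\le e$.
\end{lemma}

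\begin{proof}
We use three properties of $\varphi$:
\begin{align}
 \varphi(x+1)&\ge\varphi(x)/11,&&x\in\mathbb R,\label{phi1}\\
 \varphi(x+8)&\le e^{-8}\varphi(x),&&x\ge0,\label{phi2}\\
 \E[\varphi(z-D)]&\le25\varphi(z),&&z\in\mathbb R.\label{phi3}
\end{align}
The first two follow from the formula for $\varphi$, since $4e<11$. The third
is trivial for $z\le0$. For $z>0$, the density of $D$ is at most $3\varphi$,
so
\begin{align*}
 \E[\varphi(z-D)]
 &\le\varphi(z)+3e^{-z}\int_0^z\frac{dx}{(1+x)^2(1+z-x)^2}\\
 &\le\varphi(z)+\frac{6e^{-z}}{(1+z/2)^2}\le25\varphi(z).
\end{align*}
(The convolution bound \eqref{phi3} fails for exponential pauses. Tails of the
present type are familiar from \cite{CNW}.)

For $h=A,A-1,\dots,0$, define
\[
 M_h=\exp\Bigl(\frac1{50}\sum_{i=h+1}^AX(w_i)\Bigr)
 \Bigl(1+\frac{\varphi(g_h)}2\Bigr).
\]
We show that this is a supermartingale as $h$ decreases. Fix $h\ge1$, and
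condition on $D_{h+1},\dots,D_A$. These determine $g_h$ and $z=g_h-q_h$. By
\eqref{recursion}, $\Prob(w_h>0)\le\varphi(z)$. By \eqref{phi2} and
\eqref{phi3},
\[
 \E[\varphi(g_{h-1})]\le e^{-8}\E[\varphi(z-D_h)]\le\varphi(z)/100.
\]
Combining these with \eqref{onestep} and $X\le1$ yields
\begin{align}
 \E\Bigl[e^{X(w_h)/50}\Bigl(1+\frac{\varphi(g_{h-1})}2\Bigr)\Bigr]
 &\le1+\frac{\varphi(z)}{40}-\frac{\Prob(w_h\ge1)}2
   +\frac{e^{1/50}\varphi(z)}{200}\notag\\
 &\le1+\frac{\varphi(z)}{22}-\frac{\Prob(w_h\ge1)}2.\label{drift}
\end{align}

If $q_h<1$, then $\varphi(z)\le\varphi(g_h-1)\le11\varphi(g_h)$ by
\eqref{phi1}. So \eqref{drift} is at most $1+\varphi(g_h)/2$.

If $q_h\ge1$, then $w_h\ge1$ exactly when $D_h\ge z+1$. So
$\Prob(w_h\ge1)=\varphi(z+1)\ge\varphi(z)/11$, and \eqref{drift} is at most
one.

This proves the supermartingale property. Since $M_A\le3/2$, the maximal
inequality gives $\Prob(\Delta(w)\ge x)\le\frac32e^{-x/50}$. By \eqref{tail},
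the expectation in the lemma is at most $5/2<e$.
\end{proof}

To apply this lemma, we need the input to the stacks of a level to be
independent of their pauses.

\begin{lemma}\label{Z}
For all $k\ge0$ and $t\ge0$, $\E[(Z_k(t)-300m)^+]\le100$.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Let $\mathcal G_k$ be generated by the $\xi_{j,l}$ with
$l\le k$ and the pause variables of the levels below $k$.

The system consisting of the levels below $k$ evolves autonomously. Indeed,
the servers offered to a level depend only on lower levels, the clocks $H_l$
with $l\le k$ depend only on levels below $k$, and an $l$-cut uses only
$\theta_{l-1}$. A job leaves this system when it completes, when it attains
$b_{j,k}$, or when $\theta_k$ passes its release time, and it never returns.
Higher cuts do not affect the system, since $\theta_l\le\theta_k$ for $l>k$.

Consequently, $\mathcal G_k$ determines the clocks $H_{k,i}$, the $k$-cuts,
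the names appended to $\mathcal L_k$, and the attained service of each job
when it is listed. Names leave the list regardless of the status of their
jobs. So $\mathcal G_k$ also determines $A$, $g_A$, and $q_1,\dots,q_A$ for
every stack of level $k$.

The pause variables of level $k$, indexed by stack and item number, are
independent of each other and of $\mathcal G_k$. Applying Lemma
\ref{stackExcess} to each of the $m$ stacks gives
\[
 \E\Bigl[\exp\Bigl(\frac1{100}\sum_{i=1}^m\Delta(w^{k,i}(t))\Bigr)
 \Bigm|\mathcal G_k\Bigr]\le e^m.
\]
Since $o^k(t)$ is $\mathcal G_k$-measurable, Lemma \ref{thresholdExcess} now
gives $\E[e^{Z_k(t)/100}]\le e^{3m}$. The claim follows from
$x^+\le100e^{x/100}$.
\end{proof}

We can now compare the two flow times. The reference schedule below may even
use a single server of speed $m$.

\begin{theorem}\label{main}
For every instance and every reference schedule,
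\[
 \E[F]\le56000\,\ell\,(W+F^*).
\]
\end{theorem}

\begin{proof}
The total flow time is $W$ plus the total time that jobs spend waiting. Jobs
wait only when all servers are busy, which is the case for a total time of at
most $W/m$. So by Lemma \ref{top}, waiting at levels $\kappa$ and above
contributes at most $3W$. Let $\mathcal W_k$ be the set of times at which some
job of level $k$ is waiting. Then
\begin{equation}\label{split}
 F\le4W+\sum_{k<\kappa}\int_{\mathcal W_k}N_k(t)\,dt.
\end{equation}

Put $S_k=\sum_j(p_j\wedge B_k)$. During $\mathcal W_k$, all servers run jobs
of level at most $k$. By \eqref{cap},
\begin{equation}\label{measure}
 |\mathcal W_k|\le S_k/m.
\end{equation}

The set $\mathcal W_k$ is random, so to use Lemma \ref{Z} we enclose it in a
deterministic set. Let $t\in\mathcal W_k$, and let $[s,t]$ be the longest
interval ending at $t$ throughout which some job is present at a level at most
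$k$. Then $s$ is a release time, and all such jobs were released in $[s,t]$.
At least one server works on them throughout, so by \eqref{cap},
\[
 \sum_{j:\ s\le r_j\le t}(p_j\wedge B_k)\ge t-s.
\]
Consider one non-idling server of unit speed, fed with the sizes $p_j\wedge
B_k$ at the times $r_j$. The last display shows that $t$ belongs to the
closure $\mathcal B_k$ of its busy set. This set is deterministic, and
$|\mathcal B_k|=S_k$.

By Corollary \ref{pathbound},
\begin{multline*}
 \int_{\mathcal W_k}N_k(t)\,dt\le10542\,m|\mathcal W_k|
 +\int_{\mathcal B_k}(Z_k(t)-300m)^+dt\\
 +\int_0^\infty\bigl(41N_k^*(t)+80R_k(t)\bigr)dt.
\end{multline*}
By \eqref{measure} and Lemma \ref{Z}, the first two terms on the right have
total expectation at most $11000S_k$. Sum over $k$, and use \eqref{sumR},
\eqref{sumN}, and \eqref{split}, to obtain
\begin{equation}\label{almost}
 \E[F]\le4W+11000\sum_{k<\kappa}S_k+(41+1280\ell)F^*.
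\end{equation}

It remains to bound the sum, using $S_k\le W\wedge nB_k$. The terms with
$nB_k\le W$ are dominated by a geometric series and total at most $2W$. Every
other $k<\kappa$ either is zero or satisfies
\[
 \frac{W}{4n\ell}<2^k\le\frac Wm.
\]
The number of these $k$ is at most $2+(\log_2(4n\ell/m))^+\le4+3\ell/2$,
because $\log_2(n/m)\le\ell/2$ and $\log_2\ell\le\ell$. Since $\ell\ge2$,
\[
 \sum_{k<\kappa}S_k\le(6+3\ell/2)W\le5\ell W.
\]
Substituting this into \eqref{almost} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upshot}.]
We noted in Section \ref{sec:model} that DMLF is nonclairvoyant. Take an
optimal offline schedule on $m$ servers as the reference schedule. The flow
time of each job is at least its size, so $W\le F^*=F^{\rm opt}$. Since
$\ell\le2+2\log_2(1+n/m)$, the result follows from Theorem \ref{main}.
\end{proof}

\end{document}
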